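\documentclass{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ric}{\mathop{\mathrm{Ric}}\nolimits}
\newcommand{\Rm}{\mathop{\mathrm{Rm}}\nolimits}
\newcommand{\II}{\mathop{\mathrm{II}}\nolimits}
\newcommand{\Hess}{\mathop{\mathrm{Hess}}\nolimits}
\newcommand{\Div}{\mathop{\mathrm{div}}\nolimits}
\newcommand{\tr}{\mathop{\mathrm{tr}}\nolimits}
\newcommand{\Vol}{\mathop{\mathrm{Vol}}\nolimits}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}

\title{The Ricci flow and Perelman's entropy on manifolds with convex boundary}
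\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Suppose $M$ is a compact manifold with boundary of dimension $n\ge3$. We introduce a local, scale-invariant boundary condition for the Ricci flow on $M$: the product of the mean curvature and the second fundamental form of $\partial M$ is transported by a vector field built from the Ricci tensor. First, we show that every metric with strictly convex boundary is the initial value of a short-time solution, unique up to a diffeomorphism, and we give a continuation criterion. Second, we prove that Perelman's $\mathcal F$-functional and $\mathcal W$-entropy are non-decreasing on all solutions. The flow preserves lower bounds on the scalar curvature, has no nontrivial breathers, and satisfies the no local collapsing theorem up to the boundary. No symmetry, umbilicity or interior curvature condition is assumed.
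\end{abstract}

\section{Introduction}

On closed manifolds, the analysis of singularities of the Ricci flow rests on Perelman's monotonicity formulas and the no local collapsing theorem they imply. On manifolds with boundary, one would like to have a well-posed problem for which these tools remain available. This paper supplies such a problem in every dimension $n\ge3$, for all initial metrics with strictly convex boundary. We begin with an account of earlier work.

Let $M$ be a compact connected $n$-dimensional manifold with $n\ge3$ and nonempty boundary $\Sigma=\partial M$. We are concerned with the equation
\begin{align}\label{RF}
\frac{\partial}{\partial t}g(t)=-2\Ric(g(t)).
\end{align}
Given a metric $g$ on $M$, we write $g_\Sigma$, $\nu$, $\II$ and $\cH$ for the induced metric, the outward unit normal, the second fundamental form and the mean curvature of~$\Sigma$.

Shen~\cite{YS96} studied~\eqref{RF} under the umbilic condition $\II=cg_\Sigma$ with $c$ constant. Pulemotov~\cite{AP10} constructed solutions whose mean curvature is a given function of $t$. Gianniotis~\cite{PG16} prescribed $\cH$ and the conformal class of $g_\Sigma$. He obtained short-time existence for arbitrary initial metrics, uniqueness and a continuation criterion; see also~\cite{PG13}. Chow~\cite{TC22} ran the flow on the double of $M$. His solutions inherit the theory of closed manifolds, but their boundary is totally geodesic for all $t>0$.

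Much less is known about Perelman's functionals $\cF$ and $\cW$ from~\cite{GP02}. When $\Sigma\ne\emptyset$, their derivatives contain boundary integrals, which have no sign in general. Such integrals were computed in various settings by Ni~\cite{LN04}, Ecker~\cite{KE07}, Lott~\cite{JL12}, and Cortissoz and Murcia~\cite{CM12}. The starting point of our work is Pulemotov's paper~\cite{AP14}. It deals with $G$-invariant metrics on $[0,1]\times G/H$ and contains two results: the flow is well-posed under the condition
\begin{align}\label{AP_BC}
\II=F(t,g_\Sigma),
\end{align}
and $\cF$ is monotone if $\cH=0$ and the conformal class of $g_\Sigma$ is fixed. The symmetry is essential to the second result, since it forces the gradient of the potential function $f$ to vanish on $\Sigma$. Without symmetry, Jouttij\"arvi~\cite{RJ24} proved well-posedness under conditions that remove the boundary term from the first variation of Perelman's $\lambda$-functional. The derivative of $\lambda$ along~\eqref{RF} is then $2\int_M\langle\Ric,\Ric+\Hess f\rangle e^{-f}\,dV$, which still differs from the integral of a square by a boundary term. On \emph{surfaces} with convex boundary, Cortissoz and Villamar\'in~\cite{CV23} established the monotonicity of $\cW$ and no local collapsing for the flow that preserves the geodesic curvature measure of $\Sigma$. Theirs is the closest precedent for our results. To our knowledge, no boundary condition in higher dimensions has been shown to yield these conclusions for boundaries that are neither umbilic nor symmetric.

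Let us state the condition we propose. Assume $\II$ is positive-definite. Define a Riemannian metric $\sigma(g)$ and a vector field $X(g)$ on $\Sigma$ by
\begin{align}\label{def_sigma}
\sigma(g)=\cH\II,\qquad \II(X(g),Y)=\Ric(\nu,Y),\quad Y\in T\Sigma.
\end{align}
We supplement~\eqref{RF} with the requirement
\begin{align}\label{BC}
\frac{\partial}{\partial t}\sigma(g(t))=\cL_{X(g(t))}\sigma(g(t)),
\end{align}
where $\cL$ is the Lie derivative. This condition is local and involves no auxiliary data. It is invariant under diffeomorphisms and parabolic rescaling. Every Einstein metric with strictly convex boundary evolves by homotheties, whatever the shape of that boundary. In the setting of~\cite{AP14}, the field $X$ vanishes, and~\eqref{BC} turns into~\eqref{AP_BC} with $F=\sigma_0/\sqrt{\tr_{g_\Sigma}\sigma_0}$ for a fixed metric $\sigma_0$.

Section~\ref{sec_STE} proves that problem~\eqref{RF}--\eqref{BC} has a short-time solution for every initial metric with strictly convex boundary. It also establishes uniqueness and a continuation criterion. The main observation is that~\eqref{BC} amounts to a heat flow for a map $\Phi:\Sigma\to\Sigma$, associated with the functional $\int_\Sigma|d\Phi|$. This heat flow is strictly parabolic because $\Sigma$ is strictly convex and $n\ge3$.

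Section~\ref{sec_mon} develops Perelman's theory for~\eqref{RF}--\eqref{BC}. If $u=e^{-f}$ is any positive solution to the conjugate heat equation with the Neumann condition, and $\tau>0$ satisfies $\frac{d\tau}{dt}=-1$, we show that
\begin{align*}
\frac{d\cW}{dt}=2\tau\int_M\Big|\Ric+\Hess f-\frac g{2\tau}\Big|^2u\,dV+2\tau\int_\Sigma\II(\nabla f-X,\nabla f-X)\,u\,dS.
\end{align*}
Thus, the boundary term is also a square. The mechanism resembles the one that produces an additional square when the Ricci flow is coupled with the harmonic map heat flow on a closed manifold~\cite{RM12}. We deduce the no local collapsing theorem, with no assumption on the size of $\II$ or on the distance to $\Sigma$, and the no breathers theorem. We also prove that lower bounds on the scalar curvature are preserved. Some convexity is unavoidable: if $\cH<0$ at one point, then the monotonicity of $\cW$ fails under any boundary condition on the metric (Remark~\ref{rem_sharp}).

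\section{Short-time existence and uniqueness}\label{sec_STE}

Our conventions are $\II(Y,Y')=g(\nabla_Y\nu,Y')$ and $\cH=\tr_{g_\Sigma}\II$. We say that $g$ has \emph{strictly convex boundary} if $\II$ is positive-definite, as it is for a Euclidean ball. Smoothness always means smoothness up to $\Sigma$.

\subsection{The existence and uniqueness theorem}

A \emph{solution on an interval $I$} is a family of metrics $g(t)$ with strictly convex boundary, smooth on $M\times I$, that satisfies~\eqref{RF} and~\eqref{BC}. Convergence in $C^{2-}$ will mean convergence in $C^{1,\epsilon}(M)$ for every $\epsilon<1$. A solution on $(0,T)$ \emph{starts at $\hat g$} if there are diffeomorphisms $\chi_t$ of $M$ such that $\chi_t^*g(t)\to\hat g$ in $C^{2-}$ as $t\to0$. As in~\cite{PG16}, understanding the initial condition modulo diffeomorphisms allows us to avoid compatibility conditions at $\Sigma\times\{0\}$.

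\begin{theorem}\label{thm_STE}
Suppose $\hat g$ is a smooth metric on $M$ with strictly convex boundary. The following statements hold:
\begin{enumerate}
\item For some $T>0$, there exists a solution on $(0,T)$ that starts at $\hat g$.
\item If $g_1(t)$ and $g_2(t)$ are solutions on $(0,T)$ that start at $\hat g$, then $g_2(t)=\chi^*g_1(t)$ for a diffeomorphism $\chi$ independent of $t$.
\item If $g_1(t)$ and $g_2(t)$ are solutions on $[0,T)$ with $g_1(0)=g_2(0)$, then $g_1=g_2$.
\item Let $g(t)$ be a solution on $(0,T)$ with $T<\infty$. If
\begin{align*}
\sup_{t\in[T/2,T)}\Big(\max_M|\Rm|+\max_\Sigma\big(|\II|+|\II^{-1}|+|\nabla\cH|\big)\Big)<\infty,
\end{align*}
then $g(t)$ extends to a solution on $(0,T')$ for some $T'>T$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem_solitons}
Assume $\Ric(\hat g)+\Hess f=c\hat g$ with $c\in\mathbb R$ and $\partial_\nu f=0$. Then $\Hess f(\nu,Y)=-\II(\nabla f,Y)$ for $Y\in T\Sigma$, which means $X=\nabla f$. Since $\sigma$ is scale-invariant, the self-similar Ricci flow generated by $(\hat g,f)$ satisfies~\eqref{BC}. In particular, so does $(1-2ct)\hat g$ when $\hat g$ is Einstein.
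\end{remark}

\begin{remark}
We do not know whether the boundary terms in statement~4 can be omitted. For instance, we do not exclude the possibility that $\II$ degenerates in finite time while the curvature stays bounded.
\end{remark}

\subsection{Four lemmas}

Fix a smooth metric $\sigma_0$ on $\Sigma$. For a diffeomorphism $\Phi:(\Sigma,g_\Sigma)\to(\Sigma,\sigma_0)$, denote by $\Delta\Phi$ its tension field and by $|d\Phi|$ the Hilbert--Schmidt norm of its differential. Set
\begin{align*}
\cT_g(\Phi)=\Delta\Phi-d\Phi(\nabla\log|d\Phi|)=|d\Phi|\Div\frac{d\Phi}{|d\Phi|}.
\end{align*}
The first lemma rewrites~\eqref{BC} in terms of this operator.

\begin{lemma}\label{lem_map}
Let $g(t)$, $t\in I$, be a smooth family of metrics with strictly convex boundary. Suppose $\sigma(g(t_0))=\Phi_0^*\sigma_0$ for some $t_0\in I$ and some diffeomorphism $\Phi_0$. Then~\eqref{BC} holds if and only if there is a smooth family of diffeomorphisms $\Phi(t)$ of $\Sigma$ such that $\Phi(t_0)=\Phi_0$ and
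\begin{align}\label{map_BC}
\II(g(t))=\frac{\Phi^*\sigma_0}{|d\Phi|},\qquad \partial_t\Phi=\cT_{g(t)}(\Phi).
\end{align}
\end{lemma}

\begin{proof}
The first equality in~\eqref{map_BC} is equivalent to $\sigma(g)=\Phi^*\sigma_0$, because taking the trace in either one gives $\cH=|d\Phi|$. Assume it holds. The Codazzi equation reads
\begin{align}\label{Codazzi}
(\Div\II)(Y)-Y\cH=\Ric(\nu,Y)=\II(X,Y),\qquad Y\in T\Sigma.
\end{align}
Combining it with the stress-energy identity for maps~\cite{BE81}, we find
\begin{align*}
\sigma_0(\Delta\Phi,d\Phi(Y))&=\Div(\Phi^*\sigma_0)(Y)-\tfrac12Y|d\Phi|^2\\
&=\cH\II(X,Y)+\II(\nabla\cH,Y)=\sigma(g)(X+\nabla\log\cH,Y).
\end{align*}
Therefore, $\cT_g(\Phi)=d\Phi(X)$. It is now clear that~\eqref{map_BC} implies~\eqref{BC}. Conversely, assume~\eqref{BC}. Let $\theta_t$ be the flow of $-X$ with $\theta_{t_0}=\id$. Then $\theta_t^*\sigma(g(t))$ is independent of $t$. The map $\Phi(t)=\Phi_0\circ\theta_t^{-1}$ satisfies $\sigma(g)=\Phi^*\sigma_0$ and $\partial_t\Phi=d\Phi(X)$, and hence~\eqref{map_BC}.
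\end{proof}

Next, we apply the DeTurck trick~\cite{DD83}. Our gauge prescribes the direction of the normal to $\Sigma$; cf.~\cite{YS96,AP10}. Fix a defining function $r$ for $\Sigma$, a smooth projection $\pi:TM|_\Sigma\to T\Sigma$ and a smooth family of metrics $\tilde g(t)$. For a metric $h$, let $V(h)$ be the vector field with components $h^{ij}(\Gamma_{ij}^k(h)-\Gamma_{ij}^k(\tilde g))$. Given $t$-dependent vector fields $Z$ on $M$ and $N$ along $\Sigma$, consider the system
\begin{align}
&\partial_t\bar g=-2\Ric(\bar g)+\cL_W\bar g&&\text{on }M,\label{G1}\\
&dr(W)=0,\qquad\II(\bar g)=\frac{\Phi^*\sigma_0}{|d\Phi|},\qquad\bar g(N,\cdot)|_{T\Sigma}=0&&\text{on }\Sigma,\label{G2}\\
&\partial_t\Phi=\cT_{\bar g}(\Phi)+d\Phi(\pi W)&&\text{on }\Sigma,\label{G3}
\end{align}
where $W=V(\bar g)-Z$. The unknowns are the metric $\bar g(t)$ and the diffeomorphism $\Phi(t)$.

Suppose $(\bar g,\Phi)$ satisfies this system, and all the objects are smooth. Since $W$ is tangent to $\Sigma$, the equation $\partial_t\psi=-W\circ\psi$ defines diffeomorphisms $\psi_t$ of $M$. The pair $(\psi_t^*\bar g,\Phi\circ\psi_t)$ satisfies~\eqref{RF} and~\eqref{map_BC}, so $\psi_t^*\bar g$ is a solution. Conversely, suppose $(g,\Phi)$ satisfies~\eqref{RF} and~\eqref{map_BC}, and $\psi_t$ are diffeomorphisms with $\partial_t\psi=-W\circ\psi$, where $W$ is computed from $\bar g=(\psi_t)_*g$. Then $(\bar g,\Phi\circ\psi_t^{-1})$ satisfies~\eqref{G1}--\eqref{G3}, except possibly for the condition involving $N$.

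We solve~\eqref{G1}--\eqref{G3} in Sobolev spaces, in the spirit of~\cite{PW91,AP10,PG16}. Fix $q>n+2$ and $\epsilon\in(1-\frac1q,1)$. Omitting the bundles from the notation, put
\begin{align*}
E_T&=W_q^{2,1}(M\times(0,T))\times W_q^{2,1}(\Sigma\times(0,T)),\\
B_T^i&=W_q^{i-\frac1q,\frac12(i-\frac1q)}(\Sigma\times(0,T)),\qquad i=1,2.
\end{align*}
We write $H^l$ for the parabolic H\"older space $H^{l,l/2}$. The following facts are standard; see~\cite[Chapter~II]{LSU68}. The space $W_q^{2,1}$ embeds in $H^{1+\alpha}$ with $\alpha=1-\frac{n+2}q$. Functions in $W_q^{2,1}(M\times(0,T))$ have traces in $B_T^2$, and their gradients have traces in $B_T^1$. Both $B^1_T$ and $B^2_T$ are Banach algebras of continuous functions.

Given $T_0>0$, a \emph{data set} is a quadruple $(g_0,\Phi_0,Z,N)$ of the following kind. The metric $g_0$ and the diffeomorphism $\Phi_0$ are of class $C^{1,\epsilon}$. The field $Z$ lies in $L^q((0,T_0);W_q^1(M))$, its trace on $\Sigma$ lies in $B^1_{T_0}$, and $N\in B_{T_0}^2$ is transversal to $\Sigma$. Finally, $N(0)=\nu(g_0)$, and $(g_0,\Phi_0)$ satisfies~\eqref{G2} at $t=0$. Convergence of data sets refers to the norms just listed.

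\begin{lemma}\label{lem_gauge}
For every data set, the following statements hold:
\begin{enumerate}
\item For some $T>0$, system~\eqref{G1}--\eqref{G3} is satisfied by a pair $(\bar g,\Phi)\in E_T$ with initial value $(g_0,\Phi_0)$. Any two such pairs agree for small $t$.
\item If a sequence of data sets converges to the given one, then all but finitely many of its members admit such pairs on a common interval $[0,T]$, and these pairs converge in $E_T$ to one for the given data set.
\item If $Z$ and $N$ are smooth, then $(\bar g,\Phi)$ is smooth for $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth map $\Phi_*$ uniformly close to $\Phi_0$. Using the exponential map of $\sigma_0$, write $\Phi=\exp_{\Phi_*}\varphi$ for a section $\varphi$ of $\Phi_*^*T\Sigma$. Since $C^{1,\epsilon}$ embeds in the trace space $W_q^{2-2/q}$, a bounded linear operator extends the initial values to some $U^*\in E_{T_0}$. After decreasing $T_0$, we may assume that the elements of $E_{T_0}$ near $U^*$ consist of metrics and diffeomorphisms.

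Subtracting the right-hand sides from the left-hand sides in~\eqref{G1}--\eqref{G3}, we obtain a map $\cN$ from a neighbourhood of $U^*$ to $F_{T_0}$, where
\begin{align*}
F_T=L^q(M\times(0,T))\times B_T^1\times B_T^2\times L^q(\Sigma\times(0,T)).
\end{align*}
The first two conditions in~\eqref{G2} contribute the $B^1$-component. They have the form
\begin{align}\label{bc_form}
b(\bar g)\,\partial\bar g=c(\bar g,\varphi,\partial\varphi,Z)
\end{align}
with smooth $b$ and $c$, where we suppress the dependence on the point and on $t$. Equations~\eqref{G1} and~\eqref{G3} are quasilinear, and~\eqref{G3} involves at most first derivatives of $\bar g$. It follows that $\cN$ is continuously differentiable, jointly in $(\bar g,\varphi,Z,N)$.

Let ${}_0E_T\subset E_T$ consist of the elements that vanish at $t=0$. Let ${}_0F_T\subset F_T$ consist of those whose $B^1$- and $B^2$-components do. For $T<T_0$, we give these spaces the quotient norms $\|\cdot\|_T$ induced by restriction from $[0,T_0]$. Extension by zero followed by a forward shift in $t$ is strongly continuous on ${}_0E_{T_0}$ and ${}_0F_{T_0}$. Subtracting from $y$ its shift by $T$, we see that
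\begin{align}\label{small}
\|y\|_T\to0\quad\text{as }T\to0,
\end{align}
uniformly for $y$ in any compact subset of either space. By the definition of a data set, $\cN(U^*+w)\in{}_0F_{T_0}$ when $w\in{}_0E_{T_0}$.

Let $L$ be the principal part of the linearization of $\cN$, with coefficients frozen at $t=0$. It acts separately on the variation $k$ of $\bar g$ and the variation $\eta$ of $\varphi$. On $\eta$, it is a second-order system on the closed manifold $\Sigma$ whose spatial symbol is conjugate to
\begin{align*}
\eta\mapsto|\xi|^2\eta-\frac{\sigma_0(d\Phi_0(\xi),\eta)}{|d\Phi_0|^2}\,d\Phi_0(\xi),\qquad\xi\in T\Sigma.
\end{align*}
The eigenvalues of this map are $|\xi|^2$ and $|\xi|^2-\II(\xi,\xi)/\cH$. They are positive for $\xi\ne0$, since $\II$ is positive-definite and $\dim\Sigma\ge2$. Thus, the system is parabolic.

On $k$, the operator $L$ is $\partial_t-g_0^{ij}\partial_i\partial_j$ together with $\frac{n(n+1)}2$ boundary operators. Take coordinates that are $g_0$-orthonormal at a point of $\Sigma$, with $\partial_n=\nu$ and with $a,b<n$. Up to nonzero factors, the boundary operators at that point are
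\begin{align*}
k_{an},\qquad\partial_nk_{ab}-\partial_ak_{bn}-\partial_bk_{an},\qquad\partial_nk_{nn}+\sum_a(2\partial_ak_{an}-\partial_nk_{aa}).
\end{align*}
Substitute $k=\hat k\exp(zt+i\sum_a\xi_ax_a+\omega x_n)$, where $\omega=\sqrt{z+|\xi|^2}$ has positive real part. If the three expressions vanish, we obtain $\hat k_{an}=0$, then $\hat k_{ab}=0$, and then $\hat k_{nn}=0$. This is the complementing condition.

The coefficients of $L$ are H\"older continuous, and those of its boundary operators are of class $C^{1,\epsilon}$. Solonnikov's theorem~\cite[Theorem~5.4]{VS65} asserts that a parabolic problem with such coefficients satisfying the complementing condition is uniquely solvable in $W_q^{2,1}$, for right-hand sides in $L^q$ and compatible boundary data in the trace spaces; see~\cite{AP10,PG16} for its use on manifolds. Hence $L:{}_0E_T\to{}_0F_T$ is an isomorphism for each $T\le T_0$. With our choice of norms, $\|L^{-1}\|$ is at most its value $C$ for $T=T_0$.

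The operator $D\cN(U^*)-L$ is a sum of terms of two types. A term of the first type is a top-order term whose coefficient vanishes at $t=0$ and lies in $C^0$, $B^1$ or $B^2$, as appropriate. A term of the second type is compact. Indeed, in the $L^q$-components it is an $L^q$ coefficient times $k$, $\partial k$, $\eta$ or $\partial\eta$, and these depend compactly on $(k,\eta)$ in the uniform norm. In the $B^1$-component, it is a $B^1$ coefficient times $k$, $\eta$ or $\partial\eta$. These are bounded in $W_q^{s,s/2}(\Sigma\times(0,T_0))$ for every $s<1$, so they depend compactly on $(k,\eta)$ in $B^1$. In view of~\eqref{small}, the norm of $D\cN(U^*)-L$ as an operator from ${}_0E_T$ to ${}_0F_T$ tends to zero with $T$.

The map $\cN$ is local in $t$, and $D\cN$ is continuous. Consequently, there is $\rho>0$ such that, for all small $T$,
\begin{align*}
\|D\cN(U^*+w)-L\|<\frac1{2C}\quad\text{if }\|w\|_T\le\rho,\qquad\|\cN(U^*)\|_T<\frac\rho{2C}.
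\end{align*}
We can choose $\rho$ so that, for each such $T$, these inequalities persist for all sufficiently close data sets. The map $w\mapsto w-L^{-1}\cN(U^*+w)$ is then a contraction of the ball $\|w\|_T\le\rho$, and it depends continuously on the data set. This gives existence and statement~2. By~\eqref{small}, every pair in question lies in this ball when $T$ is small enough. Statement~1 follows.

To prove statement~3, assume $\bar g$ and $\varphi$ lie in $H^{l+\alpha}$ away from $t=0$ for some integer $l\ge1$. This is true for $l=1$. We may view~\eqref{G3} as a linear parabolic system for $\varphi$ with coefficients and right-hand side in $H^{l-1+\alpha}$. Cutting off in $t$ and applying the Schauder theory of~\cite{VS65}, we get $\varphi\in H^{l+1+\alpha}$ away from $t=0$. Now $b$ and $c$ in~\eqref{bc_form} lie in $H^{l+\alpha}$, while the lower-order part of~\eqref{G1} lies in $H^{l-1+\alpha}$. The computations of symbols above are valid at every time, by~\eqref{G2}. The same theory therefore yields $\bar g\in H^{l+1+\alpha}$ away from $t=0$. Induction on $l$ completes the proof.
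\end{proof}

The third lemma is statement~3 of Theorem~\ref{thm_STE}. Its proof adapts Hamilton's argument~\cite{RH95}.

\begin{lemma}\label{lem_uniq}
Two solutions $g_1(t)$ and $g_2(t)$ on $[0,T)$ with $g_1(0)=g_2(0)$ coincide.
\end{lemma}

\begin{proof}
It suffices to prove that they coincide for small $t$. Equation~\eqref{RF} determines all $t$-derivatives at $t=0$, so $g_1-g_2$ vanishes there to infinite order. Consider the harmonic map heat flow from $(M,g_2(t))$ to $(M,g_1(t))$,
\begin{align*}
\partial_t\psi=\Delta_{g_2(t),g_1(t)}\psi,\qquad\psi_0=\id,
\end{align*}
under the conditions that $\psi_t(\Sigma)\subset\Sigma$ and that $d\psi_t(\nu(g_2))$ be $g_1$-orthogonal to $\Sigma$. Embed $M$ in its double and extend $g_1(t)$ smoothly. Write $\psi=\exp v$ with respect to a fixed metric that is a product near $\Sigma$. We obtain a quasilinear parabolic system for the vector field $v$, with the heat operator as its principal part. To leading order, the boundary conditions are $dr(v)=0$ and $g_1(\partial_\nu v,\cdot)|_{T\Sigma}=0$. They clearly satisfy the complementing condition. The field $v=0$ solves the problem to infinite order at $t=0$, so the compatibility conditions of all orders hold. The contraction and bootstrapping arguments used for Lemma~\ref{lem_gauge} thus produce $\psi$ on a short interval, smooth up to $t=0$. For small $t$, the map $\psi_t$ is $C^1$-close to the identity and preserves $\Sigma$. Hence it is a diffeomorphism of $M$.

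Take $\tilde g=g_1$, $Z=0$, $N=\nu(g_1)$ and $\sigma_0=\sigma(g_1(0))$. For $\bar g=(\psi_t)_*g_2$, the harmonic map heat flow reads $\partial_t\psi=-V(\bar g)\circ\psi$. The orthogonality condition says that $\bar g(N,\cdot)|_{T\Sigma}=0$. Let $\Phi_1$ and $\Phi_2$ be the maps that Lemma~\ref{lem_map} associates with $g_1$ and $g_2$ when $\Phi_0=\id$. Both $(g_1,\Phi_1)$ and $(\bar g,\Phi_2\circ\psi_t^{-1})$ satisfy~\eqref{G1}--\eqref{G3}, and they have the same initial value. By Lemma~\ref{lem_gauge}, $\bar g=g_1$ for small $t$. Then $V(\bar g)=0$, $\psi_t=\id$ and $g_2=g_1$.
\end{proof}

Suppose $\hat g$ is smooth and has strictly convex boundary. If $\tilde g=\hat g$ and $\sigma_0=\sigma(\hat g)$, then $(\hat g,\id,0,\nu(\hat g))$ is a data set. We call the corresponding family $\bar g(t)$ from Lemma~\ref{lem_gauge} the \emph{DeTurck flow of $\hat g$}. Our last lemma allows us to restart a solution with a uniform existence time.

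\begin{lemma}\label{lem_restart}
Let $g(t)$ be a solution on $(0,T)$. Suppose $t_j\in(0,T)$ and $\chi_j$ are diffeomorphisms such that $\chi_j^*g(t_j)$ converges in $C^{2-}$ to a metric $g_\infty$ with strictly convex boundary. After passing to a subsequence, we can find $\delta>0$ and solutions $g_j(t)$ on $[0,\delta]$ such that:
\begin{enumerate}
\item The equality $g_j(t)=\chi_j^*g(t_j+t)$ holds whenever both sides are defined.
\item If $g_\infty$ is smooth and $t\in(0,\delta]$, then $g_j(t)$ is isometric to a metric $\bar g_j(t)$ that converges uniformly, as $j\to\infty$, to the DeTurck flow of $g_\infty$ at time $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h_j(t)=\chi_j^*g(t_j+t)$ and $\sigma_0=\sigma(g(t_1))$. By Lemma~\ref{lem_map}, there are isometries $\Phi_j$ from $\sigma(h_j(0))$ to $\sigma_0$. The metrics $\sigma(h_j(0))$ converge to $\sigma(g_\infty)$ in $C^{0,\epsilon'}$ for every $\epsilon'<1$. In particular, the maps $\Phi_j$ are uniformly bi-Lipschitz, and we may assume they converge uniformly. Their components in harmonic coordinates for $\sigma_0$ are $\sigma(h_j(0))$-harmonic functions. By~\cite[Theorem~8.32]{GT01}, they are bounded in $C^{1,\epsilon'}$. Thus, $\Phi_j$ converges in $C^{1,\epsilon}$ to an isometry $\Phi_\infty$ from $\sigma(g_\infty)$ to $\sigma_0$.

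Let $\tilde g$ be a fixed smooth metric, equal to $g_\infty$ if the latter is smooth. Let $\mathcal E$ be a linear extension operator for vector fields that is bounded from $W_q^{1-1/q}(\Sigma)$ to $W_q^1(M)$ and preserves smoothness. Choose a smooth $\zeta:[0,\infty)\to[0,1]$ equal to $1$ near $0$ and supported in $[0,1)$. With $\zeta_j(t)=\zeta(t/\delta_j)$ and $0<\delta_j<T-t_j$, define the smooth vector fields
\begin{align*}
Z_j&=\zeta_jV(h_j(t))+(1-\zeta_j)\,\mathcal E\big(V(h_j(0))|_\Sigma\big),\\
N_j&=\zeta_j\nu(h_j(t))+(1-\zeta_j)\,\nu(h_j(0)).
\end{align*}
Fix $j$ and let $\delta_j\to0$. Then $Z_j$ tends to $\mathcal E(V(h_j(0))|_\Sigma)$ in $L^q((0,T_0);W_q^1(M))$. On $\Sigma$, the differences $Z_j-V(h_j(0))$ and $N_j-\nu(h_j(0))$ are $O(\delta_j)$ along with their spatial derivatives, and their $t$-derivatives stay bounded. So these differences tend to zero in $B^2_{T_0}$. Recall that $\epsilon>1-\frac1q$. If the numbers $\delta_j$ are small enough, it follows that the data sets $(h_j(0),\Phi_j,Z_j,N_j)$ converge to
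\begin{align*}
\big(g_\infty,\ \Phi_\infty,\ \mathcal E(V(g_\infty)|_\Sigma),\ \nu(g_\infty)\big).
\end{align*}

Lemma~\ref{lem_gauge} yields metrics $\bar g_j(t)$ on a common interval $[0,\delta]$. While $\zeta_j=1$, the metric $h_j(t)$ and the map from Lemma~\ref{lem_map} also satisfy~\eqref{G1}--\eqref{G3} for the $j$th data set, with $W=0$. The two pairs therefore agree for small $t$, and $\bar g_j$ is smooth on $M\times[0,\delta]$. Pulling it back by the flow of $-W$, we obtain a solution $g_j(t)$ on $[0,\delta]$ with $g_j(0)=h_j(0)$. Statement~1 follows from Lemma~\ref{lem_uniq}.

If $g_\infty$ is smooth, then $V(g_\infty)=0$, and the isometry $\Phi_\infty$ is smooth. Composing the limiting map with $\Phi_\infty^{-1}$, we see that $\lim\bar g_j$ satisfies the system that defines the DeTurck flow of $g_\infty$. Statement~2 follows from Lemma~\ref{lem_gauge} once we decrease $\delta$.
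\end{proof}

\subsection{The argument for existence, uniqueness and continuation}

\begin{proof}[Proof of Theorem~\ref{thm_STE}]
Let $\bar g(t)$, $t\in[0,T]$, be the DeTurck flow of $\hat g$. It is smooth for $t>0$. We may apply Lemma~\ref{lem_gauge} with arbitrarily large $q$, and the resulting flows agree with $\bar g$ for small $t$. Hence $\bar g(t)\to\hat g$ in $C^{2-}$. If $\psi_t$ is the flow of $-W$ with $\psi_{T/2}=\id$, then $\psi_t^*\bar g(t)$ is a solution on $(0,T)$ that starts at $\hat g$. This proves statement~1. Statement~3 is Lemma~\ref{lem_uniq}.

Now let $g(t)$ be any solution that starts at $\hat g$. Apply Lemma~\ref{lem_restart} with $t_j\to0$. For small $t>0$, the metric $g(t_j+t)$ tends to $g(t)$, and it is isometric to $\bar g_j(t)$, which tends to $\bar g(t)$. By the Arzel\`a--Ascoli theorem, there is a distance-preserving bijection from $(M,g(t))$ to $(M,\bar g(t))$. Such a bijection is smooth in the interior by the Myers--Steenrod theorem. The transformation law for the Christoffel symbols then bounds all its derivatives, so it is smooth up to $\Sigma$.

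In the setting of statement~2, let $\mathcal I_t$ be the set of isometries from $(M,g_2(t))$ to $(M,g_1(t))$. It is compact in the uniform topology, and we have shown that it is nonempty for small $t$. Lemma~\ref{lem_uniq} implies $\mathcal I_s\subset\mathcal I_t$ for $s<t$. Consequently, the sets $\mathcal I_t$ have a common element $\chi$. This proves statement~2.

For statement~4, we follow~\cite{PG16} in using the compactness theorem of~\cite[Section~3]{AKKLT04}. It concerns a sequence of smooth metrics on $M$ for which the diameter, the Ricci curvatures of $M$ and $\Sigma$, and the Lipschitz norm of $\cH$ are uniformly bounded. Let $\varrho$ denote the distance to $\Sigma$. Assume that, for some uniform $i_0>0$,
\begin{enumerate}
\item[(a)] the injectivity radius of $\Sigma$ is at least $i_0$;
\item[(b)] the normal exponential map embeds $\Sigma\times[0,2i_0)$ in $M$;
\item[(c)] the injectivity radius at each interior point $x$ is at least $\min\{i_0,\varrho(x)\}$.
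\end{enumerate}
The theorem says that a subsequence converges in $C^{2-}$ modulo diffeomorphisms.

Let us verify these hypotheses for $g(t)$ with $t\in[T/2,T)$. The metrics are uniformly equivalent by~\eqref{RF}. This bounds the diameters of $M$ and of the components of $\Sigma$, and it bounds the volumes of balls from below. The Gauss equation bounds the curvature of $\Sigma$. The injectivity radius estimate of~\cite{CGT82} now gives~(a). By the Riccati equation, there is a uniform $r_0>0$ such that $\Sigma$ has no focal points within distance $r_0$ and its local parallel hypersurfaces at distance less than $r_0$ are strictly convex.

Suppose the distance $b$ from $\Sigma$ to its cut locus is less than $r_0$. Then two normal geodesics of length $b$ end at the same point $x$. They define smooth local distance functions $\varrho_1$ and $\varrho_2$ near $x$, with $\nabla\varrho_1\ne\nabla\varrho_2$ and $\Delta\varrho_i<0$. Thus, there are points arbitrarily close to $x$ where $\varrho_1+\varrho_2<2b$. Start at one of them and move along the negative gradient of the larger function until the two are equal. The sum does not increase, so we reach a point where $\varrho_1=\varrho_2<b$. This contradicts the definition of $b$ and proves~(b).

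By convexity, the restriction of $\varrho$ to a geodesic has no interior local minimum with value less than $r_0$. Given $s\in(0,r_0)$, consider a shortest geodesic loop based in the set $\{\varrho\ge s\}$, if there is one. It stays in this set. Assume its length is less than the lower bound on the conjugate radius given by $|\Rm|$. Then it is a closed geodesic, for otherwise sliding the base point along it would produce a shorter loop. It therefore lies in $\{\varrho\ge r_0\}$, where~\cite{CGT82} bounds its length from below. We obtain a lower bound on the length of geodesic loops that is independent of $s$ and $t$. Klingenberg's lemma yields~(c).

Thus, $\chi_j^*g(t_j)$ converges in $C^{2-}$ for some $t_j\to T$ and some diffeomorphisms $\chi_j$. The limit has strictly convex boundary because $\II^{-1}$ is bounded. Lemma~\ref{lem_restart} extends $g(t)$ up to time $t_j+\delta$, which exceeds $T$ for large $j$.
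\end{proof}

\section{Perelman's functionals}\label{sec_mon}

In this section, $R$ is the scalar curvature, while $dV$ and $dS$ are the Riemannian measures on $M$ and $\Sigma$. We will use the conjugate heat equation with the Neumann condition,
\begin{align}\label{CHE}
-\partial_tu=\Delta u-Ru\quad\text{on }M,\qquad\partial_\nu u=0\quad\text{on }\Sigma.
\end{align}
Under~\eqref{RF}, it preserves $\int_Mu\,dV$.

\subsection{The scalar curvature}

Condition~\eqref{BC} enters the monotonicity formulas through the following identity.

\begin{lemma}\label{lem_R}
Every solution satisfies $\partial_\nu R=2\II(X,X)$ on $\Sigma$.
\end{lemma}

\begin{proof}
Under a variation $h$ of the metric, the mean curvature changes according to the standard formula
\begin{align*}
2\cH'=\partial_\nu\tr h-(\Div h)(\nu)-\Div_\Sigma\big(h(\nu,\cdot)|_{T\Sigma}\big)-\langle\II,h\rangle.
\end{align*}
Put $h=-2\Ric$. The contracted Bianchi identity and~\eqref{def_sigma} give
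\begin{align}\label{Ht1}
\partial_t\cH=-\tfrac12\partial_\nu R+\Div_\Sigma(\II(X,\cdot))+\langle\II,\Ric\rangle.
\end{align}
On the other hand, $\cH^2=\tr_{g_\Sigma}\sigma(g)$. Differentiating this equality in $t$, applying~\eqref{BC} and dividing by $2\cH$, we find
\begin{align}\label{Ht2}
\partial_t\cH=\langle\II,\Ric\rangle+X\cH+\langle\II,\nabla X\rangle.
\end{align}
Finally, \eqref{Codazzi} implies
\begin{align*}
\Div_\Sigma(\II(X,\cdot))=\II(X,X)+X\cH+\langle\II,\nabla X\rangle.
\end{align*}
It remains to compare~\eqref{Ht1} with~\eqref{Ht2}.
\end{proof}

\begin{theorem}\label{thm_R}
On every solution, $\min_MR(g(t))$ is non-decreasing. If the solution starts at $\hat g$, then $R(g(t))\ge\min_MR(\hat g)$ for all $t$.
\end{theorem}

\begin{proof}
We have $\partial_tR=\Delta R+2|\Ric|^2$ and $\partial_\nu R\ge0$. The first assertion follows from the maximum principle.

For the second, we argue by duality; cf.~\cite{JSZ21}. By Theorem~\ref{thm_STE}, we may assume that $g(t)=\psi_t^*\bar g(t)$ for $t\le t_1$, where $t_1$ is small and $\bar g$ is the DeTurck flow of $\hat g$. Solve~\eqref{CHE} backwards from a smooth function $u(t_1)\ge0$ with integral $1$ and support in the interior of $M$. Then
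\begin{align*}
\frac d{dt}\int_MRu\,dV=2\int_M|\Ric|^2u\,dV+\int_\Sigma u\,\partial_\nu R\,dS\ge0.
\end{align*}
The function $\bar u=u\circ\psi_t^{-1}$ satisfies $-\partial_t\bar u=\Delta_{\bar g}\bar u-W\bar u-R(\bar g)\bar u$, and its derivative along $\nu(\hat g)$ vanishes. Here, $R(\bar g)\in L^q$, and the other coefficients are continuous up to $t=0$. Hence $\bar u\in W_q^{2,1}(M\times(0,t_1))$, and $\bar u(t)$ converges in $C^1$ to some $\bar u(0)\ge0$ with integral $1$. Integration by parts shows that $\int_MR(h)w\,dV_h$ is continuous in $(h,w)$ with respect to the $C^1$ topology. Consequently,
\begin{align*}
\int_MR(g(t_1))u(t_1)\,dV\ge\int_MR(\hat g)\bar u(0)\,dV_{\hat g}\ge\min_MR(\hat g).
\end{align*}
Since $u(t_1)$ and the small number $t_1$ are arbitrary, the proof is complete.
\end{proof}

\subsection{Monotonicity of $\cF$ and $\cW$}

For a positive function $u=e^{-f}$ and a number $\tau>0$, Perelman's functionals are
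\begin{align*}
\cF(g,u)&=\int_M(R+|\nabla f|^2)u\,dV,\\
\cW(g,u,\tau)&=\tau\cF(g,u)+\int_M\Big(f-\frac n2\log(4\pi\tau)-n\Big)u\,dV.
\end{align*}
We do not add any boundary terms to them.

\begin{theorem}\label{thm_mon}
Let $g(t)$ be a solution. Suppose $u=e^{-f}$ is smooth and satisfies~\eqref{CHE}, and $\tau(t)>0$ satisfies $\frac{d\tau}{dt}=-1$. Then
\begin{align*}
\frac d{dt}\cF(g,u)&=2\int_M|\Ric+\Hess f|^2u\,dV+2\int_\Sigma\II(\nabla f-X,\nabla f-X)\,u\,dS,\\
\frac d{dt}\cW(g,u,\tau)&=2\tau\int_M\Big|\Ric+\Hess f-\frac g{2\tau}\Big|^2u\,dV\\
&\hphantom{=}~+2\tau\int_\Sigma\II(\nabla f-X,\nabla f-X)\,u\,dS.
\end{align*}
In particular, both functionals are non-decreasing in $t$.
\end{theorem}

\begin{proof}
Set $P=2\Delta f-|\nabla f|^2+R$ and $v=\big(\tau P+f-\frac n2\log(4\pi\tau)-n\big)u$. Because $\partial_\nu f=0$, we have $\cF=\int_MPu\,dV$ and $\cW=\int_Mv\,dV$. Let $\Box^*=-\partial_t-\Delta+R$. Perelman's pointwise identities read
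\begin{align*}
\Box^*v=-2\tau\Big|\Ric+\Hess f-\frac g{2\tau}\Big|^2u,\qquad\Box^*(Pu)=-2|\Ric+\Hess f|^2u.
\end{align*}
The first is~\cite[Proposition~9.1]{GP02}. The second follows if we replace $\tau$ with $\tau+c$, divide by $c$ and let $c\to\infty$. For any smooth $w$,
\begin{align*}
\frac d{dt}\int_Mw\,dV=-\int_M\Box^*w\,dV-\int_\Sigma\partial_\nu w\,dS.
\end{align*}
Thus, the interior terms are as claimed. The boundary terms are $-\int_\Sigma u\,\partial_\nu P\,dS$ for $\cF$ and $\tau$ times this for $\cW$.

Equation~\eqref{CHE} implies $P=-2\partial_tf+|\nabla f|^2-R$. Differentiating $g(\nu,Y)=0$ in $t$, we get $g(\partial_t\nu,Y)=2\Ric(\nu,Y)$ for $Y\in T\Sigma$. The gradient of $f$ is tangent to $\Sigma$. Differentiating the equality $\partial_\nu f=0$ in $t$ and along $\nabla f$, we therefore obtain
\begin{align*}
\partial_\nu\partial_tf=-2\Ric(\nu,\nabla f),\qquad\partial_\nu|\nabla f|^2=-2\II(\nabla f,\nabla f).
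\end{align*}
Consequently, along any Ricci flow on $M$,
\begin{align}\label{bdy_term}
-\partial_\nu P=2\II(\nabla f,\nabla f)-4\Ric(\nu,\nabla f)+\partial_\nu R.
\end{align}
By~\eqref{def_sigma} and Lemma~\ref{lem_R}, the right-hand side equals $2\II(\nabla f-X,\nabla f-X)$.
\end{proof}

\begin{remark}\label{rem_sharp}
Consider any smooth Ricci flow on $M$, and suppose $\cH(x_0)<0$ at some time. Choose a smooth function $\phi$, positive away from $x_0$, with $\partial_\nu\phi=0$ and $\phi=|x|^2/4$ in Fermi coordinates near $x_0$. Solve~\eqref{CHE} backwards from $u=(4\pi\tau)^{-n/2}e^{-\phi/\tau}$. Since $\Hess\phi-g/2=O(|x|)$, the interior term in $\frac d{dt}\cW$ at that time stays bounded as $\tau\to0$. By~\eqref{bdy_term}, the boundary term is $\cH(x_0)(4\pi\tau)^{-1/2}+O(1)$. Thus, $\cW$ is not monotone when $\tau$ is small.
\end{remark}

If $u=\phi^2$, then $|\nabla f|^2u=4|\nabla\phi|^2$. Written in terms of $\phi$, the functionals $\cF$ and $\cW$ extend continuously to $W_2^1(M)$. Let $\lambda(g)$ and $\mu(g,\tau)$ be their infima over all $\phi$ with $\int_M\phi^2\,dV=1$.

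\begin{corollary}\label{cor_mu}
Let $g(t)$ be a solution on $[t_1,t_2]$, and let $\tau>0$. Then
\begin{align*}
\lambda(g(t_1))\le\lambda(g(t_2)),\qquad\mu(g(t_1),\tau+t_2-t_1)\le\mu(g(t_2),\tau).
\end{align*}
\end{corollary}

\begin{proof}
Take a normalized $\phi\in W_2^1(M)$. We may assume $\phi\ge0$. Solve~\eqref{CHE} backwards from $u(t_2)=\phi^2$. We claim that
\begin{align}\label{rough}
\cW(g(t),u(t),\tau+t_2-t)\le\cW(g(t_2),\phi^2,\tau),\qquad t\in[t_1,t_2).
\end{align}
If $\phi$ is smooth and positive with $\partial_\nu\phi=0$, then $u(t)\to\phi^2$ in $C^2$, and~\eqref{rough} follows from Theorem~\ref{thm_mon}. The Neumann heat semigroup of $g(t_2)$ approximates a general $\phi$ in $W_2^1(M)$ by such functions. The corresponding solutions to~\eqref{CHE} converge smoothly, for $t<t_2$, to the positive function $u$. This proves~\eqref{rough} and the inequality for $\mu$. The argument for $\lambda$ is the same.
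\end{proof}

\subsection{Collapsing and breathers}

We are ready to prove the no local collapsing theorem. Below, $B(x,r)$ is the set of points of $M$ at $g(t)$-distance less than $r$ from $x$. It may meet $\Sigma$, and $x$ may lie on $\Sigma$.

\begin{theorem}\label{thm_NLC}
Suppose $g(t)$ is a solution on $(0,T)$ that starts at $\hat g$, with $T<\infty$. For every $\rho>0$, there exists $\kappa=\kappa(\hat g,T,\rho)>0$ with the following property. If $x\in M$, $t\in(0,T)$, $r\in(0,\rho]$ and $R(g(t))\le r^{-2}$ on $B(x,r)$, then
\begin{align*}
\Vol_{g(t)}B(x,r)\ge\kappa r^n.
\end{align*}
\end{theorem}

\begin{proof}
With Corollary~\ref{cor_mu} available, we can use Perelman's argument; see~\cite[Section~4]{GP02} and~\cite[Section~13]{KL08}. By Theorem~\ref{thm_STE}, the solution is determined by $\hat g$ up to a diffeomorphism, so we may let the constants depend on it. Choose $t_0>0$ such that $\frac12\hat g\le\chi_t^*g(t)\le2\hat g$ for $t\le t_0$. The assertion is evident for these $t$.

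Given a normalized $\phi$ on $(M,g(t_0))$, put $D=\int_M|\nabla\phi|^2\,dV$. The Jensen and Sobolev inequalities yield $\int_M\phi^2\log\phi^2\,dV\le\frac n2\log(C_0(1+D))$. Therefore,
\begin{align}\label{coercive}
\cW(g(t_0),\phi^2,\tau)\ge4\tau D+\tau\min_MR(g(t_0))-\frac n2\log\big(4\pi C_0\tau(1+D)\big)-n.
\end{align}
For $\tau\le T+\rho^2$, the right-hand side is bounded below by a constant $-C_1$. Corollary~\ref{cor_mu} gives $\mu(g(t),s^2)\ge-C_1$ whenever $t\ge t_0$ and $s\le\rho$.

Write $v(s)=\Vol_{g(t)}B(x,s)$. For $s\le r$, take a Lipschitz function with values in $[0,1]$ that equals $1$ on $B(x,s/2)$, vanishes outside $B(x,s)$, and has gradient at most $2/s$. Let $\phi$ be its normalization. Jensen's inequality implies $-\int_M\phi^2\log\phi^2\,dV\le\log v(s)$. Since $s^2R\le1$ on $B(x,s)$, we conclude that
\begin{align}\label{test}
-C_1\le\cW(g(t),\phi^2,s^2)\le16\frac{v(s)}{v(s/2)}+\log\frac{v(s)}{s^n}.
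\end{align}
The ratio $v(s)/v(s/2)$ tends to $2^n$ as $s\to0$. Let $s$ be the first of the numbers $r,r/2,r/4,\dots$ for which it is at most $3^n$. Then $v(r)/r^n\ge v(s)/s^n$, and~\eqref{test} bounds the latter from below by $\exp(-C_1-16\cdot3^n)$.
\end{proof}

Our final result says that the self-similar solutions of Remark~\ref{rem_solitons} are the only ones that are periodic modulo scaling and diffeomorphisms. The arguments are those of Perelman~\cite{GP02} and Ivey~\cite{TI93}.

\begin{theorem}
Suppose $g(t)$ is a solution on $[t_1,t_2]$, where $t_1<t_2$, and $g(t_2)=c\chi^*g(t_1)$ for some $c>0$ and some diffeomorphism $\chi$.
\begin{enumerate}
\item If $c<1$, then $g(t_1)$ satisfies $\Ric+\Hess f=\frac1{2\tau}g$ for some $\tau>0$ and some smooth $f$ with $\partial_\nu f=0$.
\item If $c\ge1$, then $g(t_1)$ is an Einstein metric.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume $c<1$. Put $\tau(t)=\frac{t_2-t_1}{1-c}+t_1-t$. Then $\tau(t_2)=c\tau(t_1)$, and $\mu(g(t),\tau(t))$ takes the same value at $t_1$ and $t_2$. An estimate of the form~\eqref{coercive} and the Rellich theorem show that $\mu(g(t_2),\tau(t_2))$ is attained by some $\phi\ge0$. Solve~\eqref{CHE} backwards from $\phi^2$. By~\eqref{rough} and Theorem~\ref{thm_mon}, the quantity $\cW(g(t),u(t),\tau(t))$ is constant on $[t_1,t_2)$. The formula for its derivative gives statement~1.

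Assume $c\ge1$. Let $y(t)$ and $\bar R(t)$ be the minimum and the average of $R(g(t))$, and let $v(t)$ be the volume of $M$. We have $v'=-\bar Rv$ and $v(t_2)\ge v(t_1)$. Since $y$ is non-decreasing, $y(t_1)\le0$. If $y(t_1)=0$, then $R\ge0$, and hence $R$ vanishes identically. Its evolution equation shows that $\Ric=0$. Otherwise, $y\le y(t_2)=y(t_1)/c<0$ on $[t_1,t_2]$. Lemma~\ref{lem_R} and the maximum principle imply that the Lipschitz function $y$ satisfies $y'\ge\frac2ny^2$ almost everywhere. Thus,
\begin{align*}
\big(yv^{2/n}\big)'\ge\frac2nv^{2/n}y(y-\bar R)\ge0.
\end{align*}
The scale-invariant quantity $yv^{2/n}$ takes the same value at $t_1$ and $t_2$, so both inequalities are equalities. This means $R=y$ and $y'=\frac2ny^2$. The evolution equation for $R$ now gives $|\Ric|^2=R^2/n$, and statement~2 follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKKLT04}
M. Anderson, A. Katsuda, Y. Kurylev, M. Lassas, M. Taylor, Boundary regularity for the Ricci equation, geometric convergence, and Gel'fand's inverse boundary problem, Invent. Math.~158 (2004) 261--321.

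\bibitem{BE81}
P. Baird, J. Eells, A conservation law for harmonic maps, in: Geometry Symposium, Utrecht 1980, Lecture Notes in Math.~894, Springer, Berlin, 1981, 1--25.

\bibitem{CGT82}
J. Cheeger, M. Gromov, M. Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds, J.~Differential Geom.~17 (1982) 15--53.

\bibitem{TC22}
T.-K.A. Chow, Ricci flow on manifolds with boundary with arbitrary initial metric, J.~reine angew. Math.~783 (2022) 159--216.

\bibitem{CM12}
J.C. Cortissoz, A. Murcia, The Ricci flow on surfaces with boundary, arXiv:1209.2386.

\bibitem{CV23}
J.C. Cortissoz, J.J. Villamar\'in, A variational free-boundary Ricci flow on surfaces with boundary, arXiv:2310.20555.

\bibitem{DD83}
D.M. DeTurck, Deforming metrics in the direction of their Ricci tensors, J.~Differential Geom.~18 (1983) 157--162.

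\bibitem{KE07}
K. Ecker, A formula relating entropy monotonicity to Harnack inequalities, Comm. Anal. Geom.~15 (2007) 1025--1061.

\bibitem{PG16}
P. Gianniotis, The Ricci flow on manifolds with boundary, J.~Differential Geom.~104 (2016) 291--324.

\bibitem{PG13}
P. Gianniotis, Boundary estimates for the Ricci flow, arXiv:1311.3162.

\bibitem{GT01}
D. Gilbarg, N.S. Trudinger, Elliptic partial differential equations of second order, Springer, Berlin, 2001.

\bibitem{RH95}
R.S. Hamilton, The formation of singularities in the Ricci flow, in: Surveys in differential geometry, Vol.~II, Int. Press, Cambridge,~MA, 1995, 7--136.

\bibitem{TI93}
T. Ivey, Ricci solitons on compact three-manifolds, Differential Geom. Appl.~3 (1993) 301--307.

\bibitem{JSZ21}
W. Jiang, W. Sheng, H. Zhang, Weak scalar curvature lower bounds along Ricci flow, arXiv:2110.12157.

\bibitem{RJ24}
R. Jouttij\"arvi, Novel boundary conditions for the Ricci flow, arXiv:2403.09169.

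\bibitem{KL08}
B. Kleiner, J. Lott, Notes on Perelman's papers, Geom. Topol.~12 (2008) 2587--2855.

\bibitem{LSU68}
O.A. Lady\v{z}enskaja, V.A. Solonnikov, N.N. Ural'ceva, Linear and quasilinear equations of parabolic type, Amer. Math. Soc., Providence,~RI, 1968.

\bibitem{JL12}
J. Lott, Mean curvature flow in a Ricci flow background, Comm. Math. Phys.~313 (2012) 517--533.

\bibitem{RM12}
R. M\"uller, Ricci flow coupled with harmonic map flow, Ann. Sci. \'Ec. Norm. Sup\'er.~45 (2012) 101--142.

\bibitem{LN04}
L. Ni, The entropy formula for linear heat equation, J.~Geom. Anal.~14 (2004) 87--100.

\bibitem{GP02}
G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.

\bibitem{AP10}
A. Pulemotov, Quasilinear parabolic equations and the Ricci flow on manifolds with boundary, J.~reine angew. Math.~683 (2013) 97--118.

\bibitem{AP14}
A. Pulemotov, The Ricci flow on domains in cohomogeneity one manifolds, arXiv:1410.7505.

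\bibitem{YS96}
Y. Shen, On Ricci deformation of a Riemannian metric on manifold with boundary, Pacific J.~Math.~173 (1996) 203--221.

\bibitem{VS65}
V.A. Solonnikov, On boundary value problems for linear parabolic systems of differential equations of general form, Proc. Steklov Inst. Math.~83 (1965).

\bibitem{PW91}
P. Weidemaier, Local existence for parabolic problems with fully nonlinear boundary condition; an $L_p$-approach, Ann. Mat. Pura Appl.~160 (1991) 207--222.

\end{thebibliography}
\end{document}
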